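\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\Eqn}{\mathrm{Eqn}}
\newcommand{\fork}{\mathrm{fork}}
\newcommand{\Next}{\mathrm{Next}}
\newcommand{\ok}{\mathsf{ok}}
\newcommand{\QV}{\mathcal{Q}}

\title{The Finite Basis Problem for Graphical Regular Logic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
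We ask when finitely many graphical rules suffice to prove every entailment in a regular calculus attached to a finite structure. Our first result is a general completeness theorem: every finite relational structure with a Mal'tsev polymorphism has a finite complete set of rules, which can be computed from the structure. In particular, the compatible relations of any finite group, ring, module, or quasigroup have a finite complete graphical calculus. Our second result is that, for the calculus of equations over a finite algebra, the existence of a finite complete set of rules is undecidable, and indeed $\Sigma^0_2$-hard. This solves Tarski's finite basis problem for quasi-identities. It also shows that no algorithm decides whether a finite-valued logic has a finite Hilbert calculus.

\medskip\noindent
Keywords: regular logic, primitive positive formula, finite basis, Mal'tsev operation, quasivariety
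\end{abstract}

\section{Introduction}

A formula built from $=$, $\mathtt{true}$, $\wedge$, and $\exists$ can be drawn as a wiring diagram, with a shell for each atom and a wire for each variable. Fong and Spivak \cite{FS} organize these diagrams into a \emph{regular calculus}: a functor that assigns a poset of predicates to each context and a monotone map to each wiring diagram. The functor laws become rules for reasoning with pictures.

Those rules hold in every model. To reason about a particular model we must add rules of its own, and we would like finitely many to be enough. Graphical linear algebra is the standard example: over a finite field, a finite list of rules proves every inclusion between linear relations \cite{BSZ,BE}. Completeness theorems of this kind are usually proved one model at a time, by finding a normal form. Our first goal is to prove one for a large class of models at once. Our second goal is to show that the existence of a finite complete set of rules can be undecidable.

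For a class $\mathcal K$ of structures in a finite signature, let $P_{\mathcal K}$ be the regular calculus whose predicates are the regular formulas, ordered by entailment in $\mathcal K$ and taken up to equivalence.

\begin{definition}
A \emph{basis} for $P_{\mathcal K}$ is a set of entailments valid in $\mathcal K$ from which all the others can be derived by graphical reasoning. The calculus is \emph{finitely based} if it has a finite basis.
\end{definition}

When $\mathcal K$ consists of a single relational structure $\bA$, we write $\Def(\bA)$ for $P_{\mathcal K}$. Its predicates are the primitive positive definable relations of $\bA$. A \emph{polymorphism} of $\bA$ is a homomorphism $\bA^n\to\bA$ with $n\geq1$. A ternary operation $m$ is \emph{Mal'tsev} if
\[
m(x,y,y)=x\qquad\text{and}\qquad m(x,x,y)=y.
\]

\begin{theorem}\label{thm.complete}
If a finite relational structure $\bA$ has a Mal'tsev polymorphism, then $\Def(\bA)$ is finitely based. A finite basis can be computed from $\bA$.
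\end{theorem}

A finite algebra $\bM$ determines a regular calculus $\Inv(\bM)$, whose predicates in $n$ variables are the subuniverses of $\bM^n$. This is the predicates construction of \cite{FS}, applied to the variety generated by $\bM$ and restricted to the powers of $\bM$.

\begin{corollary}\label{cor.algebras}
If a finite algebra $\bM$ has a Mal'tsev term, then $\Inv(\bM)$ is presented by finitely many generators and finitely many rules. This applies to all finite groups, rings, modules, and quasigroups.
\end{corollary}

Proposition~\ref{prop.sharp} gives a converse: among finitely generated idempotent varieties, only the Mal'tsev ones guarantee a finite basis for all compatible structures.

A finite algebra also determines a calculus of \emph{equations}. Let $\QV(\bM)$ be the class of algebras that embed in a power of $\bM$, and put $\Eqn(\bM)=P_{\QV(\bM)}$. This calculus is finitely based exactly when the quasi-identities
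\[
s_1=t_1\wedge\dots\wedge s_k=t_k\ \vdash\ s=t
\]
true in $\bM$ follow from finitely many of them (Lemma~\ref{lem.quasi}). Whether this can be decided is Tarski's finite basis problem for quasi-identities.

\begin{theorem}\label{thm.undecidable}
No algorithm decides, given a finite algebra $\bM$ of finite signature, whether $\Eqn(\bM)$ is finitely based, or equivalently whether $\bM$ has a finite basis of quasi-identities. The problem is $\Sigma^0_2$-hard, so neither its positive nor its negative instances are recursively enumerable.
\end{theorem}

A \emph{finite matrix} is a finite algebra with a set of designated values. It defines a consequence relation on terms, namely preservation of designation.

\begin{corollary}\label{cor.matrices}
No algorithm decides whether the consequence relation of a finite matrix is generated by finitely many axiom schemes and rule schemes.
\end{corollary}

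The rules produced by Theorem~\ref{thm.complete} are very large, and we make no attempt to simplify them. We also leave open whether one can decide, for an arbitrary finite relational structure $\bA$, if $\Def(\bA)$ is finitely based.

\subsection*{Related work}

Regular calculi were introduced in \cite{FS} and developed in \cite{cFS}. Completeness of graphical reasoning for the class of all structures is a form of the Chandra--Merlin theorem \cite{CM}, as shown by Bonchi, Seeber, and Soboci\'nski \cite{BSS}. The closest precursors of Theorem~\ref{thm.complete} are the calculi of linear relations \cite{BSZ,BE} and affine relations \cite{BPSZ}. They have short explicit rules and also cover infinite fields, but their proofs depend on linear algebra.

That $\Inv(\bM)$ has finitely many \emph{generators} when $\bM$ has a Mal'tsev term is a theorem of Aichinger, Mayr, and McKenzie \cite{AMM}, extending \cite{Aich}. For general finite algebras, Moore showed that finite generation is undecidable \cite{Moore}. Section~\ref{sec.forks} adapts the method of \cite{Aich,AMM}, which combines a well-quasi-order on words with the forks of Bulatov and Dalmau \cite{BD}. The same order appears in the Gr\"obner methods of Sam and Snowden \cite{SS}. Our contribution is the passage from generators to \emph{rules} in Section~\ref{sec.complete}. Its first step is modelled on Buchberger's criterion.

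McKenzie proved that one cannot decide whether a finite algebra has a finite basis of \emph{identities} \cite{McKb}. To our knowledge the question for quasi-identities has remained open; see \cite{MM,Jack} for background. The two properties are quite different. For example, every finite group has a finite basis of identities, whereas it has a finite basis of quasi-identities if and only if its nilpotent subgroups are abelian \cite{Ols}. We borrow McKenzie's idea of simulating a machine in a power of an algebra, with one coordinate for each tape cell \cite{McKa}. The passage from many sorts to one is standard \cite{MRS}, and the passage from algebras to logics follows Moraschini and Raftery \cite{MR}. Finite matrices without a finite calculus have been known since the 1970s \cite{Urq}.

\subsection*{Outline}

Section~\ref{sec.background} translates finite bases into statements about models. Section~\ref{sec.forks} shows that certain families of relations can be built one coordinate at a time, by steps of bounded size. Section~\ref{sec.complete} shows that finitely many rules let us carry out these steps in any model, and proves Theorem~\ref{thm.complete}. Section~\ref{sec.undecidable} proves Theorem~\ref{thm.undecidable}, and is independent of Sections~\ref{sec.forks} and~\ref{sec.complete}.

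\subsection*{Notation}

Signatures are finite, relation symbols have positive arity, and structures are nonempty. The universe of $\bA$ is $A$. Tuples are functions: for $x\in X^I$ and $\lambda\colon J\to I$, we write $x\lambda\in X^J$ for the composite, and for $R\subseteq X^I$ we put $R\lambda=\{x\lambda\mid x\in R\}$. A \emph{sequent} is an entailment $\varphi\vdash\psi$ between regular formulas. A structure is \emph{trivial} if it has one element and all its relations are full. A trivial structure satisfies every sequent.

\section{Background on regular calculi}\label{sec.background}

\subsection{Bases and models}

By graphical reasoning we mean monotonicity, breaking, nesting, and the rules for $\mathtt{true}$ and meets \cite[\S5.3]{FS}. Since our structures are nonempty, we add $\mathtt{true}\vdash\exists x.\mathtt{true}$. A function symbol is drawn as its graph, and we add the two rules saying that this graph is total and deterministic \cite[\S7.1]{FS}. The following is the usual completeness theorem for regular logic.

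\begin{lemma}\label{lem.models}
A sequent can be derived from a set $\Sigma$ of sequents by graphical reasoning if and only if it holds in every model of $\Sigma$.
\end{lemma}
\begin{proof}
The rules are sound. For the converse, regard a diagram with atomic shells as a finite set of wires, carrying relations and a distinguished tuple. A homomorphism from $\psi$ to $\varphi$ gives a derivation of $\varphi\vdash\psi$, by duplicating shells, discarding shells, and breaking wires. Likewise, if the premise of a rule maps into $\varphi$, we may attach a copy of the premise to $\varphi$ and replace that copy by the conclusion, using nesting and monotonicity.

Doing this for all rules and all matches gives a chain $\varphi=\varphi_0\vdash\varphi_1\vdash\cdots$ whose colimit is a model of $\Sigma$. The distinguished tuple satisfies $\varphi$ there. If it also satisfies $\psi$, then $\psi$ maps into some $\varphi_i$, and $\varphi\vdash\psi$ is derivable.
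\end{proof}

\begin{lemma}\label{lem.quasi}
For a finite algebra $\bM$, the calculus $\Eqn(\bM)$ is finitely based if and only if $\QV(\bM)$ is defined by finitely many quasi-identities.
\end{lemma}
\begin{proof}
Since $\bM$ is finite, $\QV(\bM)$ is the class of models of the quasi-identities true in $\bM$. These are sequents. By Lemma~\ref{lem.models}, a basis is therefore the same thing as a set of sequents defining $\QV(\bM)$. If a finite set of sequents defines this class, then by compactness so does a finite set of quasi-identities.
\end{proof}

\subsection{Invariant relations}

Fix a finite relational structure $\bA$, and let $r\geq2$ bound the arities of its relations. We count equality among the \emph{basic relations}. For a finite set $I$, call $R\subseteq A^I$ \emph{invariant} if it is nonempty and closed under all polymorphisms. For a nonempty finite set $N$, let
\[
F(N)\subseteq A^{A^N}
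\]
be the set of homomorphisms $\bA^N\to\bA$. It is the invariant relation generated by the projections.

Every invariant relation has a canonical definition, which we can interpret in any structure $\bB$ of the same signature.

\begin{definition}
Let $R\subseteq A^I$ be invariant, and define $\pi_i\in A^R$ by $\pi_i(u)=u(i)$. Put
\[
\bB[R]=\{(f(\pi_i))_{i\in I}\mid f\colon\bA^R\to\bB\text{ a homomorphism}\}\subseteq B^I.
\]
We write $x\in[R]$ for the regular formula defining this set. It has one quantified variable for each value of $f$.
\end{definition}

\begin{lemma}\label{lem.canonical}
For every structure $\bB$ and all invariant $R,R'\subseteq A^I$:
\begin{enumerate}
\item[(i)] if $R\subseteq R'$ then $\bB[R]\subseteq\bB[R']$;
\item[(ii)] $\bB[R\lambda]=\bB[R]\lambda$ for every map $\lambda\colon J\to I$ of finite sets;
\item[(iii)] $\bB[F(N)]$ is the set of homomorphisms $\bA^N\to\bB$;
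\item[(iv)] $\bA[R]=R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(u_j)_{j\in N}$ be a nonempty finite family in $R$, and put $p_i=(u_j(i))_j\in A^N$. The homomorphism $\bA^R\to\bA^N$ given by $a\mapsto(a(u_j))_j$ sends $\pi_i$ to $p_i$. So $(f(p_i))_i\in\bB[R]$ for every homomorphism $f\colon\bA^N\to\bB$. This gives (i).

If the family generates $R$, write each $u\in R$ as $t_u((u_j)_j)$ with $t_u\in F(N)$. Then $(t_u)_u\colon\bA^N\to\bA^R$ is a homomorphism sending $p_i$ to $\pi_i$. Thus $\bB[R]$ can be computed from any generating family. Using the family $(u\lambda)_{u\in R}$ gives (ii), and using the projections gives (iii). Part (iv) says that $R$ is closed under polymorphisms.
\end{proof}

\section{Forks and word systems}\label{sec.forks}

Assume from now until the end of Section~\ref{sec.proof} that $\bA$ has a Mal'tsev polymorphism $m$. We study families of invariant relations whose coordinates are words.

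\subsection{Definition and examples}

Fix a nonempty finite set $C$ of \emph{colours} and pairwise disjoint nonempty finite alphabets $\Lambda_\gamma$, for $\gamma\in C$. Linearly order their union $\Lambda$, and assign to each subset of $\Lambda$ a \emph{rank}, either $0$ or $1$.

An \emph{index} is a finite linearly ordered set $N$ with a surjection $c\colon N\to C$. We identify isomorphic indices. The set of \emph{words} on $N$ is
\[
W(N)=\prod_{i\in N}\Lambda_{c(i)}.
\]
A word on $N$ has length $|N|$, and it determines the colouring of $N$. Its rank is the rank of the set of letters occurring in it. We order $W(N)$ first by rank and then lexicographically.

A \emph{contraction} $\tau\colon N\to N_0$ is a colour-preserving surjection such that $\min\tau^{-1}(i)$ increases with $i$. It induces a map
\[
\tau^*\colon W(N_0)\to W(N),\qquad a\mapsto a\tau.
\]
This map is strictly increasing. Indeed, it preserves the set of letters, and if $a$ and $b$ first differ at $i$, then $a\tau$ and $b\tau$ first differ at $\min\tau^{-1}(i)$. When $a=\tau^*a_0$ we call $a_0$ a \emph{predecessor} of $a$.

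Contractions compose. If $\tau$ and $\sigma\tau$ are contractions, then so is $\sigma$. Any function on $N$ whose values determine the colours becomes a contraction onto its image, when the image is ordered by first occurrence.

\begin{definition}
A \emph{word system} consists of colours, alphabets, and ranks as above, together with an invariant relation $H(N)\subseteq A^{W(N)}$ for each index $N$, such that
\begin{equation}\label{eq.system}
H(N)\tau^*=H(N_0)\qquad\text{for every contraction }\tau\colon N\to N_0.
\end{equation}
\end{definition}

For $D\subseteq W(N)$, let $H(N)_D$ be the set of restrictions to $D$ of members of $H(N)$. The subscripts ${<}a$ and ${\leq}a$ denote the corresponding initial segments of $W(N)$.

We need two examples. In both, $C$ is an invariant subset of some $A^k$, so the colouring of an index has components $c_1,\dots,c_k\in A^N$. For a function $f$ on $A^N$, we abbreviate $(f(c_1),\dots,f(c_k))$ to $f(\bar c)$.

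\begin{example}[Restriction]\label{ex.restrict}
Let $C\subseteq A^k$ be invariant, and let $S\subseteq A^k$ be a basic relation that meets $C$. Take each $\Lambda_\gamma$ to be a copy of $A$, so that $W(N)=A^N$, and give every word rank $0$. Put
\[
H(N)=\{t\in F(N)\mid t(\bar c)\in S\}.
\]
This set is closed under polymorphisms, and it contains the projection to any $i$ with $c(i)\in S$. The inclusion $\subseteq$ in \eqref{eq.system} holds because $\tau^*c_l=c_l$. For the other inclusion, choose a section $s$ of $\tau$ and lift $t_0\in H(N_0)$ to the map $a\mapsto t_0(as)$.
\end{example}

\begin{example}[Gluing]\label{ex.glue}
Let $S\subseteq A^k\times A$ be invariant, where $k\geq0$. Let $C$ be its projection to $A^k$, and put $S_\gamma=\{b\mid(\gamma,b)\in S\}$. Take $\Lambda_\gamma$ to be a copy of $A^{S_\gamma}$. Then
\[
W(N)=A^{\widetilde N},\qquad\text{where }\widetilde N=\{(i,b)\mid i\in N,\ b\in S_{c(i)}\}.
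\]
Put $H(N)=F(\widetilde N)$. A contraction induces a surjection $\widetilde N\to\widetilde N_0$, so \eqref{eq.system} holds as before.

Identify $A^N$ with the set of words that do not depend on $b$, and define the word $e$ by $e(i,b)=b$. Whether a word lies in $A^N\cup\{e\}$ depends only on its set of letters. We give these words rank $0$ and all others rank $1$. Thus $A^N\cup\{e\}$ is an initial segment.
\end{example}

\subsection{Every word system has a bound}

The \emph{fork} of a word $a\in W(N)$ is
\[
\fork(a)=\{(g(a),g'(a))\mid g,g'\in H(N)\text{ agree on all words below }a\}\subseteq A^2.
\]

\begin{lemma}\label{lem.fork}
Let $\tau\colon N\to N_0$ be a contraction and let $a=\tau^*a_0$. Then $\fork(a)\subseteq\fork(a_0)$. If equality holds, then a map $g\colon W(N)_{\leq a}\to A$ belongs to $H(N)_{\leq a}$ if and only if
\[
g|_{<a}\in H(N)_{<a}\qquad\text{and}\qquad g\tau^*\in H(N_0)_{\leq a_0}.
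\]
\end{lemma}
\begin{proof}
The inclusion, and the necessity of the two conditions, follow from \eqref{eq.system} and the fact that $\tau^*$ is strictly increasing.

Suppose that the forks agree and that $g$ satisfies both conditions. Choose $g_1\in H(N)$ agreeing with $g$ below $a$. Then $g_1\tau^*$ and $g\tau^*$ agree below $a_0$, so $(g_1(a),g(a))\in\fork(a_0)=\fork(a)$. Hence there are $g_2,g_3\in H(N)$ that agree below $a$, with $g_2(a)=g_1(a)$ and $g_3(a)=g(a)$. The element $m(g_1,g_2,g_3)$ of $H(N)$ agrees with $g$ below $a$ and at $a$.
\end{proof}

\begin{definition}
A \emph{bound} for a word system is an integer $d\geq|\Lambda|^r$ such that every word has a predecessor of length at most $d$ with the same fork.
\end{definition}

\begin{proposition}\label{prop.bound}
Every word system has a bound.
\end{proposition}
\begin{proof}
Call a word \emph{reduced} if no shorter predecessor has the same fork. Every word has a reduced predecessor with the same fork, so it suffices to bound the lengths of reduced words. If they are unbounded, there is a sequence of reduced words of strictly increasing lengths, all with the same fork and the same set of letters.

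In each word, underline the first occurrence of each letter. Higman's lemma \cite{Hig} says that in any infinite sequence of words over a finite alphabet, some word is a subsequence of a later one. So our sequence contains a word $a_0\in W(N_0)$ and a longer word $a\in W(N)$, with an increasing injection $\iota\colon N_0\to N$ that preserves letters and underlining.

Put $\tau(\iota(i))=i$. For $j$ outside the image of $\iota$, let $\tau(j)$ be the first position of the letter $a(j)$ in $a_0$. In the latter case $\iota(\tau(j))$ is the first position of that letter in $a$, so it is less than $j$. Hence $\min\tau^{-1}(i)=\iota(i)$, and $\tau$ is a contraction with $a=\tau^*a_0$. This contradicts the assumption that $a$ is reduced.
\end{proof}

\section{Finite bases for Mal'tsev structures}\label{sec.complete}

Say that a property of structures $\bB$ is \emph{finitely forced} if there is a finite set of sequents, true in $\bA$, all of whose models have the property. By Lemma~\ref{lem.models}, we must show that satisfying all the sequents true in $\bA$ is finitely forced.

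Lemma~\ref{lem.canonical} shows that $R\mapsto\bB[R]$ always respects existential quantification. The work lies in making it respect conjunction. We do this in three lemmas, on extension, gluing, and restriction. The proof of Theorem~\ref{thm.complete} is completed in Section~\ref{sec.proof}.

\subsection{Extending locally correct maps}

Fix a word system from Example~\ref{ex.restrict} or~\ref{ex.glue}, and an integer $d\geq|\Lambda|^r$.

\begin{definition}
Let $D$ be an initial segment of $W(N)$. A map $g\colon D\to B$ is \emph{locally correct} if
\[
g\tau^*\in\bB[H(N_0)_{D_\tau}],\qquad\text{where }D_\tau=(\tau^*)^{-1}(D),
\]
for every contraction $\tau\colon N\to N_0$ with $|N_0|\leq d$.
\end{definition}

For fixed $N$ and $D$, local correctness is a regular formula in the values of $g$. It is preserved by restriction to a smaller initial segment, and by composition with any $\tau^*$.

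\begin{lemma}\label{lem.local}
\begin{enumerate}
\item[(i)] Suppose every word in $W(N)$ has a predecessor of length at most $d$ with the same fork. Then the locally correct maps $D\to A$ are exactly the members of $H(N)_D$.
\item[(ii)] For any $\bB$, a locally correct map $W(N)\to B$ is a homomorphism from the corresponding power of $\bA$ to $\bB$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Members of $H(N)_D$ are locally correct by \eqref{eq.system}. The converse follows from Lemma~\ref{lem.fork}, by induction on $|D|$.

(ii) Let $g$ be locally correct, and let the words $a_1,\dots,a_l$ satisfy a basic relation. The map $(a_1,\dots,a_l)\colon N\to\Lambda^l$ gives a contraction $\tau\colon N\to N_0$ with $|N_0|\leq d$, and $a_j=\tau^*b_j$ for some words $b_j$. Since $\tau$ is surjective, the $b_j$ satisfy the same relation. By Lemma~\ref{lem.canonical}(i) and (iii), $g\tau^*$ is a homomorphism, so the $g(a_j)$ satisfy it too.
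\end{proof}

For each word $a$, choose a predecessor $a_0$ of length at most $d$ whose fork has the least possible size, and a contraction $\tau$ with $a=\tau^*a_0$. Call $(a_0,\tau)$ the \emph{pattern} of $a$. Patterns exist, since every word has a predecessor of length at most $|\Lambda|$. Consider the following finite condition, which holds whenever $d$ is a bound:
\begin{equation}\tag{$\dagger$}
\text{every word of length $\leq d^2$ has a predecessor of length $\leq d$ with the same fork.}
\end{equation}

\begin{lemma}[Extension]\label{lem.extend}
Assume $(\dagger)$. The following are finitely forced, simultaneously for all indices $N$.
\begin{enumerate}
\item[(i)] Let $a\in W(N)$ have pattern $(a_0,\tau\colon N\to N_0)$. If $g\colon W(N)_{\leq a}\to B$ is locally correct below $a$ and $g\tau^*\in\bB[H(N_0)_{\leq a_0}]$, then $g$ is locally correct.
\item[(ii)] Every locally correct map on an initial segment of $W(N)$ extends to a locally correct map on $W(N)$.
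\end{enumerate}
\end{lemma}
\begin{proof}
For each contraction $\sigma\colon N_2\to N_0$ with $|N_2|\leq d^2$, and each $a_2=\sigma^*a_0$ with $\fork(a_2)=\fork(a_0)$, impose the sequent
\begin{equation}\label{eq.overlap}
\big(h|_{<a_2}\text{ is locally correct}\big)\ \wedge\ h\sigma^*\in[H(N_0)_{\leq a_0}]\quad\vdash\quad h\text{ is locally correct}.
\end{equation}
Here $h$ is a tuple of variables indexed by $W(N_2)_{\leq a_2}$. There are finitely many such sequents. They are true in $\bA$ by $(\dagger)$, Lemma~\ref{lem.local}(i), and Lemma~\ref{lem.fork}.

(i) Let $\tau_1\colon N\to N_1$ be a contraction with $|N_1|\leq d$. The map $(\tau,\tau_1)$ gives a contraction $\tau_2\colon N\to N_2$ with $|N_2|\leq d^2$, and we have $\tau=\sigma\tau_2$ and $\tau_1=\sigma_1\tau_2$ for contractions $\sigma$ and $\sigma_1$. Put $a_2=\sigma^*a_0$, so that $a=\tau_2^*a_2$.

By $(\dagger)$, the word $a_2$ has a predecessor $a_3$ of length at most $d$ with
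\[
\fork(a_3)=\fork(a_2)\subseteq\fork(a_0).
\]
Since $a_3$ is also a predecessor of $a$, the choice of $a_0$ forces equality. We may therefore apply \eqref{eq.overlap} to $h=g\tau_2^*$, and conclude that $h$ is locally correct. In particular $g\tau_1^*=h\sigma_1^*$ lies in the required set.

(ii) Let $g$ be locally correct on $W(N)_{<a}$, and let $(a_0,\tau)$ be the pattern of $a$. Then $g\tau^*\in\bB[H(N_0)_{<a_0}]$. By Lemma~\ref{lem.canonical}(ii), this tuple extends to a member of $\bB[H(N_0)_{\leq a_0}]$. Take its value at $a_0$ as $g(a)$, apply (i), and repeat.
\end{proof}

\begin{corollary}\label{cor.compute}
If $(\dagger)$ holds, then $d$ is a bound. Hence a bound can be computed from $\bA$ and the data defining the system.
\end{corollary}
\begin{proof}
Let $a\in W(N)$ have pattern $(a_0,\tau)$, and let $g_0,g_0'\in H(N_0)$ agree below $a_0$. Lift $g_0$ to $g\in H(N)$ by \eqref{eq.system}. Apply Lemma~\ref{lem.extend} with $\bB=\bA$. It shows that the map which agrees with $g$ below $a$ and sends $a$ to $g_0'(a_0)$ is locally correct, and extends to a locally correct map $g'$ on $W(N)$.

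By Lemma~\ref{lem.local}(ii), $g'$ is a polymorphism. In Example~\ref{ex.restrict} it also satisfies $g'(\bar c)\in S$, since $g'\tau^*$ does. So $g'\in H(N)$, which proves $\fork(a_0)\subseteq\fork(a)$.

Finally, $(\dagger)$ can be checked by a finite computation, and it holds for some $d$ by Proposition~\ref{prop.bound}.
\end{proof}

\subsection{Gluing and restriction}

The next lemma attaches a relation of bounded arity to a relation of arbitrary arity, provided that the two agree on their shared coordinates.

\begin{lemma}[Gluing]\label{lem.glue}
For each $k\geq0$, the following is finitely forced. Let $R\subseteq A^I$ and $S\subseteq A^k\times A$ be invariant, and let $\lambda\colon\{1,\dots,k\}\to I$ be such that $R\lambda$ is the projection of $S$ to $A^k$. Put
\[
R\bowtie S=\{(u,b)\mid u\in R,\ (u\lambda,b)\in S\}.
\]
If $x\in\bB[R]$ and $(x\lambda,y)\in\bB[S]$, then $(x,y)\in\bB[R\bowtie S]$.
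\end{lemma}
\begin{proof}
There are finitely many choices of $S$, so fix one. Take the word system of Example~\ref{ex.glue}, a bound $d$ for it, and the sequents of Lemma~\ref{lem.extend}. For each index $N_0$ with $|N_0|\leq d$, add the sequent
\begin{equation}\label{eq.seed}
t\in[F(N_0)]\wedge(t(\bar c),y)\in[S]\quad\vdash\quad
\exists\tilde t.\ \tilde t\in[F(\widetilde N_0)]\wedge\tilde t|_{A^{N_0}}=t\wedge\tilde t(e)=y.
\end{equation}

We check that \eqref{eq.seed} is true in $\bA$. Choose $b_i\in S_{c(i)}$ for each $i\in N_0$, and define $t'\in F(\widetilde N_0)$ by $t'(a)=t\big((a(i,b_i))_i\big)$. Then $t'$ extends $t$. Put $\gamma=t(\bar c)$ and $y'=t'(e)$. Since $S$ is invariant, $(\gamma,y')\in S$. Colourings are surjective, so there is $j\in N_0$ with $c(j)=\gamma$. Both $(j,y')$ and $(j,y)$ lie in $\widetilde N_0$, and we may put
\[
\tilde t(a)=m\big(t'(a),\,a(j,y'),\,a(j,y)\big).
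\]
This is a polymorphism. For $a\in A^{N_0}$ the last two arguments agree, so $\tilde t(a)=t(a)$. Also $\tilde t(e)=m(y',y',y)=y$, as required.

Now let $\bB$ be a model of these sequents, and let $R,\lambda,x,y$ be given. Make $N=R$ into an index, with any order and with colouring $c(u)=u\lambda$. Then $\widetilde N=R\bowtie S$. Choose a homomorphism $f\colon\bA^N\to\bB$ with $f(\pi_i)=x_i$, and note that $f(\bar c)=x\lambda$.

For every contraction $\tau\colon N\to N_0$ with $|N_0|\leq d$, the pair $(f\tau^*,y)$ satisfies the premise of \eqref{eq.seed}. If $e\in A^N$, the conclusion shows that $f(e)=y$. So in every case there is a well-defined map on $A^N\cup\{e\}$ that extends $f$ and sends $e$ to $y$. This map is locally correct, by \eqref{eq.seed} and Lemma~\ref{lem.canonical}(ii). By Lemmas~\ref{lem.extend}(ii) and~\ref{lem.local}(ii), it extends to a homomorphism $\bA^{R\bowtie S}\to\bB$. That homomorphism witnesses $(x,y)\in\bB[R\bowtie S]$.
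\end{proof}

We can now impose an atomic condition that removes tuples from a relation. The idea is to rebuild the smaller relation from the empty context by gluing.

\begin{lemma}[Restriction]\label{lem.restrict}
It is finitely forced that $\bB$ is trivial or has the following property. Let $R\subseteq A^I$ be invariant, let $S$ be a basic relation of arity $k$, and let $\lambda\colon\{1,\dots,k\}\to I$. If $x\in\bB[R]$ and $x\lambda\in S^{\bB}$, then
\[
R'=\{u\in R\mid u\lambda\in S\}
\]
is nonempty and $x\in\bB[R']$.
\end{lemma}
\begin{proof}
There are finitely many choices of $S$ and of $C=R\lambda\subseteq A^k$, so fix both. Suppose first that $C\cap S=\varnothing$. Then $z\in[C]\wedge S(z)$ is unsatisfiable in $\bA$, and we impose the finitely many sequents saying that it entails each atomic formula in fresh variables. Since $x\lambda$ satisfies this premise, $\bB$ is trivial.

Otherwise, take the word system of Example~\ref{ex.restrict} and a bound $d$ for it. Impose the sequents of Lemma~\ref{lem.glue} for all arities less than $|A|^d$. For each index $N_0$ with $|N_0|\leq d$, add the sequent
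\begin{equation}\label{eq.small}
t\in[F(N_0)]\wedge S(t(\bar c))\quad\vdash\quad t\in[H(N_0)],
\end{equation}
which is true in $\bA$ by the definition of $H$.

Make $N=R$ into an index with $c(u)=u\lambda$, and choose a homomorphism $f\colon\bA^N\to\bB$ with $f(\pi_i)=x_i$. We claim that
\[
f|_D\in\bB[H(N)_D]\qquad\text{for every initial segment }D\text{ of }W(N)=A^N.
\]
For $D=\varnothing$, project $x\in\bB[R]$ to the empty set of coordinates.

Suppose the claim holds below $a$. Write $a=\tau^*a_0$, where $\tau\colon N\to N_0$, $|N_0|\leq d$, and $\fork(a)=\fork(a_0)$. By \eqref{eq.small} we have $f\tau^*\in\bB[H(N_0)]$, and hence
\[
(f\tau^*)|_{\leq a_0}\in\bB[H(N_0)_{\leq a_0}].
\]
By \eqref{eq.system}, the relations $H(N)_{<a}$ and $H(N_0)_{\leq a_0}$ both project onto $H(N_0)_{<a_0}$, whose arity is less than $|A|^d$. By Lemma~\ref{lem.fork},
\[
H(N)_{<a}\bowtie H(N_0)_{\leq a_0}=H(N)_{\leq a}.
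\]
So Lemma~\ref{lem.glue} gives the claim up to and including $a$.

Thus $f\in\bB[H(N)]$. Reindex along $i\mapsto\pi_i$. This takes $f$ to $x$. It takes each $t\in H(N)$ to $(t(\pi_i))_i$, which lies in $R$ by invariance, and in $R'$ because $t(\bar c)\in S$. Lemma~\ref{lem.canonical}(i) and (ii) now give $x\in\bB[R']$.
\end{proof}

\subsection{The completeness theorem}\label{sec.proof}

\begin{proof}[Proof of Theorem~\ref{thm.complete}]
Let $\Sigma$ consist of the sequents of Lemma~\ref{lem.restrict}, those of Lemma~\ref{lem.glue} for $k=0$, and the sequent $\mathtt{true}\vdash y\in[A]$. This set is finite and true in $\bA$. It is computable from $\bA$ by Corollary~\ref{cor.compute}.

Let $\bB$ be a nontrivial model of $\Sigma$, and let $\varphi\vdash\psi$ be true in $\bA$. By freeing the quantified variables of $\varphi$, we may assume that $\varphi$ is a conjunction of atoms in variables indexed by $I$. Let $x\in B^I$ satisfy $\varphi$.

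Gluing one coordinate at a time, with $k=0$ and $S=A$, shows that $x\in\bB[A^I]$. Apply Lemma~\ref{lem.restrict} once for each atom of $\varphi$. We find that the solution set $R\subseteq A^I$ of $\varphi$ is nonempty and that $x\in\bB[R]$. Every member of $R$ satisfies $\psi$ in $\bA$, so $(\pi_i)_i$ satisfies $\psi$ in $\bA^R$, with witnesses chosen coordinatewise. Homomorphisms preserve regular formulas, so $x$ satisfies $\psi$ in $\bB$.

Hence all models of $\Sigma$ satisfy all sequents true in $\bA$, and $\Sigma$ is a basis by Lemma~\ref{lem.models}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.algebras}]
By \cite{AMM}, a finite algebra with a Mal'tsev term has finitely many compatible relations whose polymorphisms are exactly its term operations of positive arity. Let $\bA$ be the structure on $M$ with these relations, together with the empty unary relation if that is a subuniverse. Every relation definable in $\bA$ by a regular formula is a subuniverse of a power of $\bM$. The converse holds by Lemma~\ref{lem.canonical}(iv). Thus $\Inv(\bM)=\Def(\bA)$, and Theorem~\ref{thm.complete} applies.
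\end{proof}

\subsection{The Mal'tsev condition cannot be weakened}

A structure is \emph{compatible} with an algebra on the same set if the operations of the algebra preserve its relations. An algebra is \emph{idempotent} if its operations satisfy $t(x,\dots,x)=x$.

\begin{proposition}\label{prop.sharp}
A finite idempotent algebra $\bM$ has a Mal'tsev term if and only if $\Def(\bA)$ is finitely based for every finite structure $\bA$ compatible with an algebra in the variety generated by $\bM$.
\end{proposition}
\begin{proof}
One direction is Theorem~\ref{thm.complete}. Suppose that $\bM$ has no Mal'tsev term. Let $\mathbf G$ be the free algebra on $x,y$ in its variety, which is finite. Let $\rho\subseteq G^2$ be the subuniverse generated by $(x,x)$, $(x,y)$, and $(y,y)$. Then $(y,x)\notin\rho$, since a term producing this pair would be Mal'tsev. By idempotence, $(g,y)\in\rho$ for all $g\in G$.

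Let $\bA$ be the digraph on $G^2$ with an edge from $(a,b)$ to $(a',b')$ when $(a,b')\in\rho$. It is compatible with $\mathbf G^2$. Every vertex has an edge to $(y,y)$, so $\bA$ satisfies
\[
\sigma_n:\qquad\mathtt{true}\vdash\exists z.\ E(v_1,z)\wedge\dots\wedge E(v_n,z)
\]
for every $n$.

Every digraph embeds in a power of $\bA$. To separate a vertex from the others, send it to $(y,y)$ and the others to $(x,y)$. To preserve a non-edge from $v$ to $v'$, use first coordinate $y$ at $v$ and $x$ elsewhere, and second coordinate $x$ at $v'$ and $y$ elsewhere.

Now let $\varphi(\bar v)\vdash\exists\bar z.\chi(\bar v,\bar z)$ be true in $\bA$, where $\varphi$ and $\chi$ are conjunctions of atoms and $\bar v$ has fewer than $2n$ entries. Eliminate by substitution the equalities that involve $\bar z$. By the embedding just given, the atoms of $\chi$ involving only $\bar v$ follow from $\varphi$ in every digraph.

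Let $\bB_n$ be the digraph on $\mathbb Z/2n$ with all edges, including loops, except those from $v$ to $v+n$. Any set of fewer than $2n$ vertices has a common neighbour in both directions. Sending all of $\bar z$ to such a neighbour shows that our sequent holds in $\bB_n$. But $\sigma_{2n}$ fails in $\bB_n$. So no finite set of sequents is a basis.
\end{proof}

\section{The finite basis problem for equations is undecidable}\label{sec.undecidable}

We consider Turing machines $T$ with tape cells $1,2,\dots$, an initial state $q_0$, and a distinguished state $q_*$, in which the machine need not halt. An instruction $(q,s,q',s',\varepsilon)$ applies in state $q$ on reading $s$. It enters state $q'$, writes $s'$, and moves the head by $\varepsilon=\pm1$. The machine starts on cell $1$ of a blank tape. Let $L(T)$ be the set of $n\geq1$ such that $T$ is at some time in state $q_*$ on cell $n$, without having left cells $1,\dots,n$.

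Our aim in this section is the following.

\begin{theorem}\label{thm.reduction}
From $T$ one can compute a finite algebra $\bM_T$ that has a finite basis of quasi-identities if and only if $L(T)$ is cofinite.
\end{theorem}

The algebras in $\QV(\bM_T)$ will carry a graph with no path from an entrance to an exit. Finitely many quasi-identities cannot say this directly, because no equation expresses that a vertex is reachable. However, a path with $n$ vertices also supplies a tape with $n$ cells. If $n\in L(T)$, running the machine on this tape generates an element, the \emph{key}, in whose presence reachability is expressed by an equation.

We first work with many-sorted algebras, all of whose sorts are nonempty. The proof is completed in Section~\ref{sec.onesort}.

\subsection{The machine algebra}

Put
\[
\Next=\{(-,-),\ (-,0),\ (0,+),\ (+,+)\}.
\]
For $1\leq i\leq n$, define the \emph{marker} $h_i\in\{-,0,+\}^n$ by letting $h_i(j)$ be the sign of $i-j$. The following facts are immediate.
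\begin{enumerate}
\item[(M1)] $h_i\in\{-,0\}^n$ if and only if $i=1$, and $h_i\in\{0,+\}^n$ if and only if $i=n$.
\item[(M2)] $(h_i(j),h_{i'}(j))\in\Next$ for all $j$ if and only if $i'=i+1$.
\item[(M3)] If a sequence of $n$ signs begins in $\{-,0\}$, ends in $\{0,+\}$, and has its consecutive pairs in $\Next$, then it is $h_1(j),\dots,h_n(j)$ for some $j$.
\end{enumerate}

Let $X$ consist of the three signs, all triples $(q,s,h)$ of a state, a tape symbol, and a sign, and two further elements $\ok$ and $\bot$. Define the following operations on $X$. They take the value $\bot$ in all cases not listed.
\begin{itemize}
\item $\mathrm{init}(h)=(q_0,\text{blank},h)$ for $h\in\{-,0\}$.
\item $\mathrm{fin}((q_*,s,h))=\ok$ for $h\in\{0,+\}$.
\item For each instruction $(q,s,q',s',\varepsilon)$ there is a binary operation with
\[
((q,s,0),\,h')\mapsto(q',s',h'),\qquad((q,u,h),\,h')\mapsto(q',u,h')\quad\text{for }h\neq0.
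\]
These clauses apply when the old sign $h$ and the new sign $h'$ satisfy $(h,h')\in\Next$ if $\varepsilon=+1$, or $(h',h)\in\Next$ if $\varepsilon=-1$. In the first clause the old sign is $0$.
\end{itemize}

\begin{lemma}\label{lem.machine}
The subalgebra $X_n$ of $X^n$ generated by $h_1,\dots,h_n$ contains $(\ok,\dots,\ok)$ if and only if $n\in L(T)$.
\end{lemma}
\begin{proof}
Encode the configuration with state $q$, head on cell $i$, and tape $u_1\cdots u_n$ by the tuple $((q,u_j,h_i(j)))_j$. Since $\bot$ is absorbing, a tuple without $\bot$ can be produced only from tuples without $\bot$. So consider the operations on markers, codes, and $(\ok,\dots,\ok)$.

By (M1), $\mathrm{init}$ avoids $\bot$ only on $h_1$, where it gives the initial code. By (M2), the operation of an instruction avoids $\bot$ exactly when its first argument codes a configuration to which the instruction applies, and its second argument is the marker of the next head position. It then gives the next code. By (M1), $\mathrm{fin}$ avoids $\bot$ exactly on the codes with state $q_*$ and head on cell $n$. The lemma follows by induction on terms.
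\end{proof}

\subsection{Adding a graph and a key}

The many-sorted algebra $\bS_T$ has seven sorts.
\begin{itemize}
\item The sort $X$ carries the operations above.
\item The sort $\Omega=\{0,1\}$ carries the Boolean operations and constants. For each $c\in X$ there is an operation $\chi_c\colon X\to\Omega$, the indicator function of $c$.
\item The sort of \emph{vertices} is $V=X\times\{0,1\}\times\{0,1\}$. The coordinates of $v$ are its label $\ell(v)$, its level $u(v)$, and a spare bit. Only $\ell\colon V\to X$ is an operation.
\item The sorts of \emph{edges}, \emph{entrances}, and \emph{exits} are
\begin{align*}
E&=\{(v,v')\mid(\ell(v),\ell(v'))\in\Next,\ u(v)\leq u(v')\}\times\{0,1\},\\
E_{\rm in}&=\{v\mid\ell(v)\in\{-,0\},\ u(v)=1\}\times\{0,1\},\\
E_{\rm out}&=\{v\mid\ell(v)\in\{0,+\},\ u(v)=0\}\times\{0,1\}.
\end{align*}
Their projections to $V$ are operations, called $\mathrm{src}$, $\mathrm{tgt}$, $\mathrm{in}$, and $\mathrm{out}$. The last coordinate is again a spare bit.
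\item The sort $Z$ is obtained from $X\times V\times\{0,1\}$ by identifying $(\ok,v,0)$ with $(\ok,v,1)$ whenever $u(v)=1$, and then adding two spare elements. There are operations $p_0,p_1\colon X\times V\to Z$, given by $p_i(x,v)=(x,v,i)$.
\end{itemize}

Write $K(x)$ for the equation $\chi_{\ok}(x)=1$, and $I(x,v)$ for the equation $p_0(x,v)=p_1(x,v)$. In $\bS_T$, the latter says that $x=\ok$ and $u(v)=1$. Let $\Sigma_0$ be the following finite set of quasi-identities, all of which are true in $\bS_T$.
\begin{enumerate}
\item[(A1)] $\Omega$ is a Boolean algebra. For each $x$, the elements $\chi_c(x)$ are pairwise disjoint and have join $1$. If $\chi_c(x)=\chi_c(x')$ for all $c$, then $x=x'$. For each operation $g$ on $X$ and each tuple $\bar c$ of elements of the finite set $X$,
\[
\textstyle\bigwedge_i\chi_{c_i}(x_i)\leq\chi_{g(\bar c)}(g(\bar x)).
\]
\item[(A2)] For $e$ of the appropriate sort, each of the following equals $1$:
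\begin{gather*}
\textstyle\bigvee_{(h,h')\in\Next}\chi_h(\ell(\mathrm{src}\,e))\wedge\chi_{h'}(\ell(\mathrm{tgt}\,e)),\\
\chi_-(\ell(\mathrm{in}\,e))\vee\chi_0(\ell(\mathrm{in}\,e)),\qquad
\chi_0(\ell(\mathrm{out}\,e))\vee\chi_+(\ell(\mathrm{out}\,e)).
\end{gather*}
\item[(A3)] If $p_i(x,v)=p_j(x',v')$, then $x=x'$ and $v=v'$.
\item[(A4)] The four rules
\begin{align*}
I(x,v)&\vdash K(x),& K(x)&\vdash I(x,\mathrm{in}\,e),\\
I(x,\mathrm{src}\,e)&\vdash I(x,\mathrm{tgt}\,e),& I(x,\mathrm{out}\,e)&\vdash0=1.
\end{align*}
\item[(A5)] If $0=1$, then any two elements of the same sort are equal.
\end{enumerate}

Let $\bD$ be a model of $\Sigma_0$. A \emph{key} of $\bD$ is an element $x$ satisfying $K(x)$; by (A1) there is at most one. A \emph{crossing of length $n$} is a sequence of vertices $v_1,\dots,v_n$, not necessarily distinct, such that $v_1$ is in the image of $\mathrm{in}$, $v_n$ is in the image of $\mathrm{out}$, and there is an edge from each $v_i$ to $v_{i+1}$.

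By (A1), each ultrafilter of $\Omega^{\bD}$ defines a homomorphism to $\bS_T$ on the sorts $\Omega$ and $X$. It sends $x$ to the unique $c$ for which $\chi_c(x)$ is in the ultrafilter. These homomorphisms separate the elements of both sorts, and $x$ is a key exactly when they all send it to $\ok$.

\begin{lemma}\label{lem.crossing}
A model $\bD$ of $\Sigma_0$ in which $0\neq1$ belongs to $\QV(\bS_T)$ if and only if it has no crossing.
\end{lemma}
\begin{proof}
If $\bD\in\QV(\bS_T)$, then there is a homomorphism $\bD\to\bS_T$, because $0\neq1$. Along the image of a crossing, the level would start at $1$, never decrease, and end at $0$. So there is no crossing.

Conversely, suppose there is none. If $\bD$ has a key $k$, put $U=\{v\mid I(k,v)\}$. Otherwise let $U$ be the set of vertices reachable from the image of $\mathrm{in}$. In either case $U$ contains the image of $\mathrm{in}$, is closed under following edges, and misses the image of $\mathrm{out}$. In the first case this is (A4).

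Given an ultrafilter, let $f$ be the associated homomorphism on $\Omega$ and $X$. Extend it as follows.
\begin{itemize}
\item Give $f(v)$ the label $f(\ell(v))$, level $1$ if and only if $v\in U$, and any spare bit.
\item On edges, entrances, and exits, use the images of their vertices and any spare bit. These values lie in the required sorts, by (A2) and the properties of $U$.
\item Send $p_i(x,v)$ to $p_i(f(x),f(v))$, and send the other elements of $Z^{\bD}$ to spare elements in any way.
\end{itemize}
The last clause is well defined. By (A3), the only possible coincidence is $p_0(x,v)=p_1(x,v)$. In that case $x$ is the key and $v\in U$, so the two images agree. Thus $f$ is a homomorphism.

It remains to separate elements. Ultrafilters separate $\Omega$ and $X$. Spare bits separate vertices, edges, entrances, and exits. The spare elements separate each element of $Z^{\bD}$ outside the images of $p_0$ and $p_1$ from all others. If $(x,v)\neq(x',v')$, then any $f$ separating these pairs separates $p_i(x,v)$ from $p_j(x',v')$.

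Finally, suppose $p_0(x,v)\neq p_1(x,v)$. If $x$ is not a key, choose an ultrafilter with $f(x)\neq\ok$. If $x$ is the key, then $v\notin U$, so $f(v)$ has level $0$. In both cases the two images differ.
\end{proof}

\begin{lemma}\label{lem.key}
If a model $\bD$ of $\Sigma_0$ has a crossing of length $n\in L(T)$, then $0=1$ in $\bD$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem.machine}, there is a term $w$ with $w(h_1(j),\dots,h_n(j))=\ok$ for all $j$. Let $v_1,\dots,v_n$ be the crossing. By (A2) and (M3), every ultrafilter sends the labels $\ell(v_1),\dots,\ell(v_n)$ to $h_1(j),\dots,h_n(j)$ for some $j$. Hence $k=w(\ell(v_1),\dots,\ell(v_n))$ is a key. Now (A4) gives $I(k,v_1)$, then $I(k,v_2)$, and so on up to $I(k,v_n)$, and finally $0=1$.
\end{proof}

\begin{proposition}\label{prop.sorted}
The class $\QV(\bS_T)$ is defined by finitely many quasi-identities if and only if $L(T)$ is cofinite.
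\end{proposition}
\begin{proof}
Suppose $L(T)$ is cofinite. For each $n\notin L(T)$, add to $\Sigma_0$ the quasi-identity saying that a crossing of length $n$ entails $0=1$. The resulting finite set is true in $\bS_T$. Let $\bD$ be a model of it. If $0=1$, then $\bD$ is the empty power of $\bS_T$, by (A5). Otherwise $\bD$ has no crossing, by the new axioms and Lemma~\ref{lem.key}. So $\bD\in\QV(\bS_T)$ by Lemma~\ref{lem.crossing}.

Now let $n\geq3$ lie outside $L(T)$, and define an algebra $\bD_n$ as follows. Its sorts $\Omega$ and $X$ are $\{0,1\}^n$ and $X_n$, with coordinatewise operations. Its vertices are $1,\dots,n$, with $\ell(i)=h_i$. It has one edge from $i$ to $i+1$ for each $i<n$, one entrance at $1$, and one exit at $n$. Its sort $Z$ is $X_n\times\{1,\dots,n\}\times\{0,1\}$, with $p_i(x,v)=(x,v,i)$.

By Lemma~\ref{lem.machine}, $\bD_n$ has no key, and by construction $I$ never holds. So (A4) is vacuous. The other axioms of $\Sigma_0$ clearly hold. Since $\bD_n$ has a crossing, it is not in $\QV(\bS_T)$.

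No operation takes values in the sort of edges, so deleting any one edge of $\bD_n$ leaves a subalgebra. This subalgebra satisfies $\Sigma_0$ and has no crossing, so it lies in $\QV(\bS_T)$. An assignment to fewer than $n-1$ variables misses some edge. Hence $\bD_n$ satisfies every quasi-identity true in $\bS_T$ that has fewer than $n-1$ variables. If infinitely many $n$ lie outside $L(T)$, there is therefore no finite basis.
\end{proof}

\subsection{Returning to one sort}\label{sec.onesort}

\begin{proof}[Proof of Theorem~\ref{thm.reduction}]
Number the sorts $1,\dots,7$. For a many-sorted algebra $\bD$, let $\bD^\flat$ be the following algebra on the product of its sorts. It has the operation
\[
\delta(x_1,\dots,x_7)=(x_1(1),\dots,x_7(7)).
\]
For each operation $g$ of $\bD$, with input sorts $i_1,\dots,i_k$ and output sort $j$, it has an operation $g^\flat(x_0,x_1,\dots,x_k)$. This returns $x_0$ with its $j$th coordinate replaced by $g(x_1(i_1),\dots,x_k(i_k))$.

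Write $x\sim_i y$ for the equation $\delta(x,\dots,y,\dots,x)=x$, with $y$ in place $i$. It says that the $i$th coordinates agree. The identities
\[
\delta(x,\dots,x)=x,\qquad
\delta\big(\delta(x_{11},\dots,x_{17}),\dots,\delta(x_{71},\dots,x_{77})\big)=\delta(x_{11},\dots,x_{77})
\]
force any algebra to be, as a set, the product of its quotients by the $\sim_i$, with $\delta$ as above. Finitely many quasi-identities say that $g^\flat(x_0,\dots,x_k)\sim_i x_0$ for $i\neq j$, and that the $\sim_j$ class of this element depends only on the $\sim_{i_l}$ classes of the $x_l$. So the algebras isomorphic to some $\bD^\flat$ are defined by finitely many quasi-identities.

Homomorphisms $\bD^\flat\to\bS_T^\flat$ are exactly the maps induced by homomorphisms $\bD\to\bS_T$. Hence $\QV(\bS_T^\flat)$ consists, up to isomorphism, of the $\bD^\flat$ with $\bD\in\QV(\bS_T)$. An equation of sort $i$ translates into an equation of the form $s\sim_i t$, and a one-sorted equation translates into seven sorted equations. These translations carry finite bases to finite bases in both directions. Put $\bM_T=\bS_T^\flat$ and apply Proposition~\ref{prop.sorted}.
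\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.undecidable}]
It is $\Sigma^0_2$-complete to decide whether a given recursively enumerable set $Y$ is finite. From an index for $Y$, construct a deterministic machine $T$ that runs forever, enumerates $Y$, and eventually visits every cell. Let it keep a mark on the rightmost cell visited. Let it enter $q_*$ only when moving to a new cell, and do so exactly when it has found no new element of $Y$ since its previous such move.

For $n\geq2$, we then have $n\notin L(T)$ exactly when a new element is found between the first arrivals at cells $n-1$ and $n$. So $L(T)$ is cofinite if and only if $Y$ is finite. Apply Theorem~\ref{thm.reduction} and Lemma~\ref{lem.quasi}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.matrices}]
For an algebra $\bM$, let $\bM^{[2]}$ be $\bM^2$ with the additional operations $x\circ y=(x_1,y_2)$ and $x^\dagger=(x_2,x_1)$. Up to isomorphism, the algebras of this form are defined by finitely many identities. These say that $\circ$ satisfies the two-coordinate version of the identities for $\delta$, that $\dagger$ is an involution reversing $\circ$, and that both commute with the original operations. As in the proof of Theorem~\ref{thm.reduction}, $\QV(\bM^{[2]})$ is finitely based if and only if $\QV(\bM)$ is.

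Designate the diagonal of $\bM^{[2]}$. Then $x$ is designated exactly when $x=x^\dagger$, and $x=y$ exactly when $x\circ y^\dagger$ and $x^\dagger\circ y$ are designated. So the logic of this matrix is algebraizable in the sense of \cite{BP}, with equivalent quasivariety $\QV(\bM^{[2]})$.

For an algebraizable logic in a finite signature, the two translations turn a finite calculus into a finite basis of quasi-identities, and conversely. One adds finitely many rules saying that the translations are mutually inverse and that the translated equality is a congruence. Thus an algorithm for matrices would contradict Theorem~\ref{thm.undecidable}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Aich} E. Aichinger. Constantive Mal'cev clones on finite sets are finitely related. \emph{Proc. Amer. Math. Soc.} 138 (2010).
\bibitem{AMM} E. Aichinger, P. Mayr, and R. McKenzie. On the number of finite algebraic structures. \emph{J. Eur. Math. Soc.} 16 (2014).
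\bibitem{BE} J. C. Baez and J. Erbele. Categories in control. \emph{Theory Appl. Categ.} 30 (2015).
\bibitem{BP} W. J. Blok and D. Pigozzi. \emph{Algebraizable logics}. Mem. Amer. Math. Soc. 396 (1989).
\bibitem{BPSZ} F. Bonchi, R. Piedeleu, P. Soboci\'nski, and F. Zanasi. Graphical affine algebra. \emph{LICS} 2019.
\bibitem{BSS} F. Bonchi, J. Seeber, and P. Soboci\'nski. Graphical conjunctive queries. \emph{CSL} 2018. arXiv:1804.07626.
\bibitem{BSZ} F. Bonchi, P. Soboci\'nski, and F. Zanasi. Interacting Hopf algebras. \emph{J. Pure Appl. Algebra} 221 (2017).
\bibitem{BD} A. Bulatov and V. Dalmau. A simple algorithm for Mal'tsev constraints. \emph{SIAM J. Comput.} 36 (2006).
\bibitem{CM} A. K. Chandra and P. M. Merlin. Optimal implementation of conjunctive queries in relational data bases. \emph{STOC} 1977.
\bibitem{cFS} T. Clingman, B. Fong, and D. I. Spivak. Regular calculi I: Graphical regular logic. arXiv:2109.14123.
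\bibitem{FS} B. Fong and D. I. Spivak. Graphical regular logic. arXiv:1812.05765.
\bibitem{Hig} G. Higman. Ordering by divisibility in abstract algebras. \emph{Proc. London Math. Soc.} (3) 2 (1952).
\bibitem{Jack} M. Jackson. Flat algebras and the translation of universal Horn logic to equational logic. \emph{J. Symbolic Logic} 73 (2008).
\bibitem{MM} M. Mar\'oti and R. McKenzie. Finite basis problems and results for quasivarieties. \emph{Studia Logica} 78 (2004).
\bibitem{McKa} R. McKenzie. The residual bound of a finite algebra is not computable. \emph{Internat. J. Algebra Comput.} 6 (1996).
\bibitem{McKb} R. McKenzie. Tarski's finite basis problem is undecidable. \emph{Internat. J. Algebra Comput.} 6 (1996).
\bibitem{Moore} M. Moore. Finite degree clones are undecidable. \emph{Theoret. Comput. Sci.} 796 (2019).
\bibitem{MR} T. Moraschini and J. G. Raftery. On prevarieties of logic. \emph{Algebra Universalis} 80 (2019).
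\bibitem{MRS} A. Mu\'cka, A. B. Romanowska, and J. D. H. Smith. Many-sorted and single-sorted algebras. \emph{Algebra Universalis} 69 (2013).
\bibitem{Ols} A. Yu. Ol'shanskii. Conditional identities in finite groups. \emph{Siberian Math. J.} 15 (1974).
\bibitem{SS} S. V. Sam and A. Snowden. Gr\"obner methods for representations of combinatorial categories. \emph{J. Amer. Math. Soc.} 30 (2017).
\bibitem{Urq} A. Urquhart. A finite matrix whose consequence relation is not finitely axiomatizable. \emph{Rep. Math. Logic} 9 (1977).
\end{thebibliography}

\end{document}
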